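\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title{On the proper push-forward of characteristic cycles\\
with coefficients in a cycle module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every additive invariant of local systems with values in a cycle module gives a refinement of the characteristic cycle of a constructible complex in positive characteristic. We prove that these refinements commute with arbitrary proper push-forward, with supports and without inverting any prime.
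\end{abstract}

The characteristic cycle \cite{CC} of a constructible complex $\F$ on a smooth variety attaches an integer to each component of the singular support \cite{Be}. In characteristic $p>0$, these integers come from the rank of a Galois representation, the local Fourier transform of the vanishing cycles. Saito conjectured in \cite[Conjecture 1]{prop} that the characteristic cycle commutes with a proper push-forward $f\colon X\to Y$ in the Chow group of $f_\circ SS\F$, and proved this for certain morphisms from surfaces. He later proved it for projective varieties when $\dim f_\circ SS\F\leqq\dim Y$ \cite{cond}. Abe proved it in general after inverting $p$ \cite{Abe}. For versions in \'etale cohomology, see \cite{mu}, \cite{SXY}.

We prove the push-forward formula, in Theorem \ref{thmB}, with the rank replaced by any additive invariant with values in a cycle module. There is no assumption of projectivity, transversality or dimension. For the rank, this is Saito's conjecture in characteristic $p$ with integer coefficients. For the determinant, it is a push-forward formula for cycles of local $\ep$-factors, up to roots of unity of $p$-power order. The Chern character gives a formula in every cohomological degree. The closest earlier refinement is Takeuchi's epsilon cycle \cite{Ta}, which is defined modulo all roots of unity and satisfies a product formula for the projection of a projective variety to a point. Guignard \cite{Gu} has a product formula of a different kind, and the relation of signs with quadratic forms appears in \cite{Ta2}. The idea of refining characteristic cycles by finer additive invariants is that of Beilinson in the topological setting \cite{Be2}; see also \cite{AP}.

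The proof goes as follows. Following Laumon \cite{La} and Abe \cite{Abe}, we twist by the Artin--Schreier sheaf of $g/\pi$ and take nearby cycles at $\pi=0$. We allow $\F$ to depend on $\pi$ and attach a cycle to it (Proposition \ref{prA}), adapting arguments of \cite{Be} and \cite{CC}. Varying the speed of this dependence gives a chain of homotopies (Proposition \ref{prdeg}), which proves the formula for finite flat morphisms. We may then replace $X$ by a Frobenius twist. For a high twist, the formula becomes an equality of cycles and reduces to an index formula on the fibers (Proposition \ref{prFr}). An induction on dimension finishes the proof. The earlier index and push-forward formulas are not used.

\medskip

Let $k$ be a perfect field of characteristic $p>0$. The letter $L$ denotes a perfect extension of $k$, and what is stated over $k$ is proved over every $L$. Schemes are separated, and smooth schemes are equidimensional of finite type. The dimension of a point is that of its closure.

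Let $\Lambda$ be a finite commutative local ring of residue characteristic $\ell\neq p$, with a non-trivial character $\psi\colon{\mathbf F}_p\to\Lambda^\times$. The existence of $\psi$ is no restriction for Saito's conjecture, since $SS$ and $CC$ are unchanged by extension of $\Lambda$. We write $D(X)$ for the category of constructible complexes of finite tor-dimension and $\LL(g)$ for the Artin--Schreier sheaf of a function $g$. We abbreviate universally locally acyclic to ULA.

Let $M=(M_j)_{j\in\Z}$ be a homotopy module over $k$, that is, an object of the heart of the stable homotopy category $SH(k)$. This is the same as a Milnor--Witt cycle module \cite{Fe}. Those on which the Hopf element $\eta$ acts as $0$ are the cycle modules of Rost \cite{Ro}, by \cite{De}. {\em If $p=2$, we assume that $\eta$ acts as $0$.} For smooth $T$, we have $M_j(T)=M_j(\A^1_T)$, this group injects into its value at the generic points, and a unit $u$ acts by a symbol $[u]$ of degree $1$. We extend $M_j$ to limits of smooth schemes by continuity.

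\begin{df}
For a smooth $k$-scheme $T$, let $K(T)$ be the Grothendieck group of the locally constant objects of $D(T)$. An {\em additive invariant} with values in $M$ is a family of homomorphisms $e\colon K(T)\to M_0(T)$ commuting with all pull-backs and with push-forward by finite \'etale morphisms.
\end{df}

We give three examples.

(a) The rank is an additive invariant with values in Milnor $K$-theory $K^M$.

(b) Put $\Delta=\Lambda^\times\otimes\Z[1/p]$ and consider the cycle module $H_j(E)=H^{j+1}(E,\Delta(j))$. If $p=2$, put $M=K^M\oplus H$. If $p\neq2$, the kernel $I^{j+1}$ of $K^{MW}_j\to K^M_j$ maps to $H^{j+1}(-,\Z/2)$ by \cite{OVV}, and then to $H_j$ by $1\mapsto-1\in\Delta$. Let $M$ be the push-out of $K^{MW}$ by this morphism. In both cases $M_0(T)=H^0(T,\Z)\oplus H^1(T,\Delta)$, and $e=(\rank,\det)$ is an additive invariant. Indeed, $\det{\rm Ind}\,P$ is the corestriction of $\det P$ times the $\rank P$-th power of the sign character. The sign character is trivial in $\Delta$ if $p=2$. If $p\neq2$, it is given by the determinant of the trace form, and the trace form is the transfer of $1\in K_0^{MW}$ \cite{Ho}.

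(c) A locally constant complex has an Atiyah class ${\rm at}$ relative to $\Lambda/\Z$. For a representation $\rho$, it is the class of the cocycle $d\rho\cdot\rho^{-1}$. For each $i\geqq1$, the class ${\rm Tr}({\rm at}^i)\in H^i(T,\Omega^i_\Lambda)$ defines an additive invariant with values in $M_j(E)=H^{i+j}(E,\Omega^i_\Lambda(j))$. These are not determined by (b). For instance, let $\ell$ be odd and $\Lambda={\mathbf F}[x,y]/(x^2,y^2)$ for a finite field ${\mathbf F}$, and put $\chi=(1+x)^\alpha(1+y)^\beta$ for $\alpha,\beta\in H^1(T,\Z/\ell)$. Then $\chi\oplus\chi^{-1}$ has trivial determinant and ${\rm Tr}({\rm at}^2)=\pm4\,\alpha\cup\beta\,dx\wedge dy$.

\medskip

We define the groups in which the formula takes place. Let $a\colon X\to\Spec k$ be smooth of dimension $n$. For an $X$-scheme $T$ and a closed subset $i\colon C\to T$, put
$$H_C(T)={\rm Hom}_{SH(T)}\bigl(i_*{\mathbf 1},(a^!M)|_T\bigr).$$
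The scheme $X$ will be clear from the context. For essentially smooth $T$, this is $H^n_C(T,M_n(\omega_X))$. For smooth $T$ and $M=K^M$, it is $CH_{\dim T-n}(C)$ with its usual operations. We use the following standard properties \cite{Mo}, \cite{Fe}, \cite{DJK}.

(M1) $H_C(T)$ is contravariant for $X$-morphisms and covariant for inclusions of supports. Pull-back to a vector bundle is an isomorphism.

(M2) Let $f\colon X\to Y$ be a morphism of smooth schemes, $T$ a $Y$-scheme and $C\subset X\times_YT$ proper over $T$. There is a push-forward $H_C(X\times_YT)\to H_{f(C)}(T)$. It is functorial and commutes with pull-back in $T$ and with residues. For $T=Y=\Spec k$, we denote it by $\deg$.

(M3) Let $T$ be essentially smooth and $C$ of codimension $\geqq n$. Then $H_C(T)$ is the kernel of the residue map
$$\bigoplus_{{\rm codim}\,z=n}M_0(k(z))\to\bigoplus_{{\rm codim}\,z=n+1}M_{-1}(k(z)),$$
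where $z\in C$ and each term is twisted by a line. In this case we call its elements {\em cycles}. Cycles can be compared and glued locally.

(M4) For a finite closed $\Sigma\subset X$, we have $H_\Sigma(X)=\bigoplus_{x\in\Sigma}M_0(k(x))$, and $\deg$ is the sum of the transfers.

(M5) Let $C\subset T\times\A^1$ be closed and let $\mu$ be the coordinate. Multiplication by $[-\mu]$ followed by the residue for the uniformizer $-\mu$ defines $\spe\colon H_C(T\times\Gm)\to H_{C_0}(T)$, commuting with (M1) and (M2). If $\alpha$ and $\beta$ extend over $\A^1$, then $\spe(\alpha+[\mu]\beta)=\alpha|_{\mu=0}$, since $[-\mu][\mu]=0$. If $C=C_0\times\A^1$, every class has this form with $\alpha,\beta$ constant. Hence in that case $\spe$ is the restriction to $\mu=1$.

Let $f\colon X\to Y$ be proper on the base of a closed conical subset $C\subset T^*X$. Pull-back and push-forward along $T^*X\gets X\times_YT^*Y\to T^*Y$ define a closed conical subset $f_\circ C\subset T^*Y$ and a morphism
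$$f_!\colon H_C(T^*X)\to H_{f_\circ C}(T^*Y).$$
By (M2), we have $(gf)_!=g_!f_!$.

Next we define the local terms. Let $K_L$ be the $\pi$-adic henselization of $\bigcup_cL(\pi^{1/c})$. It is perfect and its inertia group is pro-$p$. For a rational number $r>0$, let $\theta_r$ be its automorphism $\pi^c\mapsto\pi^{rc}$. We call an algebraic extension $K$ of $K_L$ {\em admissible} if its residue field is $L$. An element $u=\pi^rw\in K^\times$, with $w$ a unit, has the leading coefficient $\lc u=\bar w$.

The ring ${\cal O}_K$ is a union of henselizations $R$ of rings $L[s]_{(s)}$ with $\lc s=1$. By the residue sequence, every element of $M_*(R[1/s])$ is of the form $\alpha+[s]\beta$ with $\alpha,\beta\in M_*(R)$. As in (M5), sending it to the reduction $\bar\alpha$ is well defined. In the limit we obtain $\spe\colon M_*(K)\to M_*(L)$, extending the reduction on $M_*({\cal O}_K)$ and satisfying
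\begin{equation}
\spe([u]\alpha)=[\lc u]\spe\alpha.\label{eqsp}
\end{equation}
It commutes with extensions of $L$ and with transfers for finite extensions of $L$, and it is invariant under $\theta_r$.

For $\G\in D(X_K)$, let $\Psi\G\in D(X_{\bar L})$ be the nearby cycles complex. Its stalk $\Psi_x\G$ at a closed point $x\in X_L$ is an object of $D(\Spec K\otimes_LL(x))$. We put
$$\ep_x(\G)=\spe e(\Psi_x\G)\in M_0(L(x)).$$
If $\Psi\G$ has finite support, these elements form a $0$-cycle $\ep(\G)$. For a complex $\F$ on $X$ or on $X_{K_k}$ and a function $g$, we write
$$\F\{g\}=\F\otimes\LL(g/\pi).$$

\begin{thm}\label{thmA}
There is a unique way to attach a cycle $CC^e\F\in H_{SS\F}(T^*X)$ to each $\F\in D(X)$, compatibly with morphisms of pairs $(M,e)$, such that
\begin{equation}
(dg^*CC^e\F)_x=\ep_x(\F\{g\})\label{eqMil}
\end{equation}
for every $L$, every function $g$ on an open subset of $X_L$ and every isolated point $x$ of $dg^{-1}(SS\F)$. For $e=\rank$, we have $CC^e\F=CC\F$.
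\end{thm}

Our main result is the following. Its left hand side makes sense because $SSRf_*\F\subset f_\circ SS\F$ \cite{Be}.

\begin{thm}\label{thmB}
Let $f\colon X\to Y$ be a morphism of smooth schemes over $k$, proper on the support of $\F\in D(X)$. For every additive invariant $e$, we have
\begin{equation}
CC^eRf_*\F=f_!CC^e\F\label{eqmain}
\end{equation}
in $H_{f_\circ SS\F}(T^*Y)$.
\end{thm}

We begin by showing that, at the prime $p$, an additive invariant sees only the rank.

\begin{lm}\label{lmP}
There is a morphism of pairs $(\widetilde M,\tilde e)\to(M,e)$, functorial in $(M,e)$, whose source satisfies the following condition:

{\rm (P)} There is a surjection $\widetilde M\to K^M$ sending $\tilde e$ to the rank, and $p$ is invertible on its kernel.
\end{lm}

\begin{proof}
Put $\tilde e=(\rank,e)$ and let $\widetilde M\subset K^M\oplus M$ be the homotopy submodule generated by its values. It surjects onto $K^M$. The element $\eta$ acts as $0$ on $\widetilde M_{(p)}=\widetilde M\otimes\Z_{(p)}$, by assumption if $p=2$ and since $4\eta=0$ otherwise.

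We show that $\tilde e(P)=\rank P\cdot\tilde e(\Lambda)$ in $\widetilde M_{(p)}$. It suffices to treat a Galois representation $P$ of a field $E$ on a free $\Lambda$-module. By transfer, restriction to a separable extension of degree prime to $p$ is injective. So we may assume that $P$ comes from a torsor under a $p$-group $G$. There is a $G$-torsor on $\A^1_E$ which is trivial at $0$ and is the given one at $1$. This follows by induction along a central series, because $H^2(\A^1_E,\Z/p)=0$ and $H^1(\A^1_E,\Z/p)\to H^1(E,\Z/p)^2$ is surjective. Homotopy invariance gives the claim.

Thus $\widetilde M_{(p)}$ is generated by $\tilde e(\Lambda)$ and is a quotient of $K^{MW}_{(p)}/\eta=K^M_{(p)}$. Hence $\widetilde M_{(p)}\to K^M_{(p)}$ is an isomorphism, and the kernel in (P) is torsion prime to $p$.
\end{proof}

It suffices to prove both theorems for $(\widetilde M,\tilde e)$. {\em From now on, we assume that $M$ satisfies} (P). Then $M_{-1}=M_{-1}[1/p]$, and a cycle with coefficients in $M$ is the same as a cycle with coefficients in $M[1/p]$ whose ranks are integers. The category $SH[1/p]$ is invariant under universal homeomorphisms \cite{EK}. Hence, for $M[1/p]$, pull-back and push-forward along purely inseparable field extensions are bijective.

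Let $E$ be a vector bundle of rank $n$ on a smooth scheme $U$, and let $V\to\Gamma(U,E)$ be a linear map from a space of finite dimension $N$. We call $V$ {\em separating} if it surjects onto $\bigoplus_iE_{x_i}$ for any set of at most three distinct geometric points $x_i$. Its {\em generic member} $v$ is the tautological section over the perfect closure of $k(V)$. The evaluation $\delta\colon U\times V\to E$ is an affine bundle.

\begin{lm}\label{lmgen}
Let $V$ be separating, let $S\subset E$ be closed of dimension $\leqq n$ and put $Z=\delta^{-1}(S)$.

{\rm 1.} We have $\dim Z\leqq N$, and $Z\to V$ is quasi-finite outside a closed subset of dimension $\leqq N-2$. In particular, $v^{-1}(S)$ is finite, and its image contains every point of $S$ of dimension $n$.

{\rm 2.} Let $A$ be a cycle on $S$ with coefficients in $M$ or in $M[1/p]$. Every point with non-zero coefficient in $A$ is the image of a point with non-zero coefficient in $v^*A$. In particular, $v^*A$ determines $A$.
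\end{lm}

\begin{proof}
1. The first inequality is clear. Let $W$ be an irreducible component of the locus where $Z\to V$ is not quasi-finite. The generic fiber of $W$ over its image has positive dimension. So the triples of distinct points in $W\times_VW\times_VW$ form a set of dimension $\geqq\dim W+2$. Since $V$ is separating, this set lies in an affine bundle of rank $N-3n$ over an open subset of $S^3$. Hence $\dim W+2\leqq N$. In particular, every point of $Z$ of dimension $N$ lies over the generic point of $V$.

2. If $s\in S$ has dimension $n$, the generic point $z$ of $\delta^{-1}(s)$ lies over the generic point of $V$ by 1. The extension $k(z)/k(s)$ is purely transcendental, so it is injective on $M_0$. Passing to the perfect closure of $k(V)$ is also injective on cycles.
\end{proof}

A {\em generic function} on a smooth affine scheme $U$ is the generic member of a finite dimensional space $V\subset\Gamma(U,{\cal O})$ which generates the ring and is separating for $d\colon V\to\Gamma(U,T^*U)$. Every sufficiently large $V$ has these properties. A cycle $A$ on $T^*U$ is determined by the $0$-cycle $dv^*A$.

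\medskip

We recall some facts on nearby cycles. For a valued field, $\Psi$ is always computed over an algebraic closure.

(N1) Over a valuation ring with algebraically closed fraction field, every constructible complex on the generic fiber has a unique ULA extension, namely its direct image \cite[Theorem 1.7]{HS}. The closed fiber of this extension is $\Psi$. Thus $\Psi$ commutes with extensions of valued fields, smooth pull-back, proper push-forward and external products.

(N2) The ULA property can be tested on valuation rings of rank one with algebraically closed fraction field, and it is local for the arc topology. If it holds over a filtered limit of affine bases, it holds at a finite stage \cite[Theorem 1.6, Proposition 1.8]{HS}.

(N3) If $\G$ on $W$ is ULA over $B$ and ${\cal H}$ on $B$ is ULA over $B'$, then $\G\otimes{\cal H}$ is ULA over $B'$ \cite{Il}.

(N4) The extension by zero $\bar\LL(z/w)$ of $\LL(z/w)$ to the plane is ULA over the $w$-line \cite[2.4.4]{KL}.

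(N5) Let $W\to B$ be of finite type with $B$ noetherian, and let $\G\in D(W)$ be ULA outside a closed subset $Z$ quasi-finite over $B$. The direct image $P$ of $\G$ by a morphism of strict localizations $W_{(x)}\to B_{(b)}$ is constructible, commutes with every base change and is locally constant outside the image of $Z$. For a specialization $t\gets u$ in $B_{(b)}$, there is a distinguished triangle
$$P_t\to P_u\to\bigoplus_{z\in Z_{(x)}\times_{B_{(b)}}t}R\Phi\G_{z\gets u}\to.$$
See \cite[Proposition 6.1]{Or} and \cite[Proposition 2.8]{CC}.

Let $x$ be an isolated characteristic point of $g$ for $\F\in D(X)$. By the base change in (N5) for the morphism $g$, the complex $\Psi_x(\F\{g\})$ is the local Fourier transform ${\mathfrak F}^{(0,\infty)}\phi_x(\F,g)[-1]$, twisted by $\LL(g(x)/\pi)$. Hence \cite[2.4.3]{La} gives
\begin{equation}
\rank\Psi_x(\F\{g\})=-\dim{\rm tot}\,\phi_x(\F,g).\label{eqLa}
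\end{equation}
Over a finite field, the determinant of this transform computes the local $\ep$-factor \cite[3.5.1.1]{La}. So in example (b), the equality (\ref{eqMil}) is a Milnor formula for local $\ep$-factors.

\begin{lm}\label{lmfin}
Let $K$ be a field with a valuation of any rank, trivial on $k$, and let $\pi\neq0$ lie in the maximal ideal. Let $X$ be of finite type over $k$, let $V\subset\Gamma(X,{\cal O})$ be of finite dimension and let $\F\in D(X_K)$. Give $K(V)$ the Gauss valuation and let $v$ be the tautological function. Then the support of $\Psi(\F\{v\})$ has finite image under $X\to V^\vee$.
\end{lm}

\begin{proof}
We may assume that $K$ is algebraically closed. For $a\in V\otimes\bar k$, the automorphism $v\mapsto v+\pi a$ of $K(V)$ preserves the valuation and is trivial on the residue field. Extend it to the valued algebraic closure. After composing with an element of the decomposition group, we may assume that it is also trivial on the residue field $\kappa'$ of the algebraic closure. By transport of structure,
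$$\Psi(\F\{v\})\simeq\Psi(\F\{v+\pi a\})=\Psi(\F\{v\})\otimes\LL(a).$$

Suppose that the image is infinite. Then there is a smooth connected curve $W\to X_{\kappa'}$ on which some cohomology sheaf of $\Psi(\F\{v\})$ is constant and non-zero, and on which some $a\in V$ is not constant. Since $\psi(1)-1$ is a unit, the Artin--Schreier torsor of $ca$ is trivial on $W$ for every $c\in\bar k$. So the finite extension $\kappa'(W)$ of $\kappa'(a)$ contains infinitely many Artin--Schreier extensions. This is a contradiction.
\end{proof}

We define a singular support for complexes depending on $\pi$. Let $K$ be an algebraically closed valued extension of $K_k$ of rank one, with ring ${\cal O}$ and residue field $\kappa$. Let $X$ be smooth over $k$ and $\F\in D(X_K)$. Consider extensions $(K',{\cal O}',\kappa')$ of the same kind, functions $g$ on open subsets of $X_{{\cal O}'}$ and points $x\in X(\kappa')$ such that $\Psi_x(\F\{g\})\neq0$. Let
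$$S(\F)\subset T^*X_\kappa$$
be the closure of the set of images of the covectors $d\bar g(x)$. It need not be conical.

The formation of $S(\F)$ commutes with extension of $K$, since two extensions embed in a third in which their residue fields are algebraically independent over $\kappa$. We have $S(\F\{g\})=S(\F)-d\bar g$. For $\F\in D(X_{K_k})$, the set $S(\F)$ is Galois stable, and we regard it as a subset of $T^*X$.

\begin{pr}\label{prS}
{\rm 1.} If $X=\A^n$, linear forms $g$ suffice to define $S(\F)$.

{\rm 2.} We have $\dim S(\F)\leqq\dim X$.

{\rm 3.} If $\F$ comes from $D(X)$, then $S(\F)\subset SS\F$.
\end{pr}

\begin{proof}
1. We follow the use of the Radon transform in \cite{Be}. Let ${\cal K}$ be the extension by zero of $\F\{x\cdot y\}$ to $(\A^n_x\times\A^n_y)_{\cal O}$. Let $E(\F)$ be the complement of the largest open subset where ${\cal K}$ is ULA over $\A^n_{y,{\cal O}}$. It lies in the closed fiber, which we identify with $T^*X_\kappa$. By (N2), it is contained in the closed subset of $S(\F)$ defined by linear forms. So it suffices to show $S(\F)\subset E(\F)$.

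Let $\widehat\F=Rpr_{2!}\F\{x\cdot y\}$ be the Fourier transform. We claim that
\begin{equation}
S(\widehat\F)\subset\{(y,-x)\mid(x,y)\in E(\F)\}.\label{eqFT}
\end{equation}
Let $d\bar g(y_0)=-x_0$ with $(x_0,y_0)\notin E(\F)$. Extend $\F\{x\cdot y+g(y)\}$ by zero to $\PP^n_x$. By proper base change, it suffices to show that its nearby cycles vanish at $(x,y_0)$ for every $x\in\PP^n(\kappa')$. By (N1), it suffices to find near this point a ULA extension over ${\cal O}'$ with zero closed fiber.

If $x=x_0$, take the tensor product of ${\cal K}$ with the ULA extension of $\LL(g/\pi)$ and apply (N3). If $x\neq x_0$, write $x\cdot y+g=z/u$ near the point, where $u$ is a local equation of the hyperplane at infinity, and $u=1$ if $x\in\A^n$. The morphism $(pr_1,z)$ to $\PP^n\times\A^1$ is smooth at $(x,y_0)$. So $\bar\LL(z/u\pi)$ is ULA over $\PP^n_{{\cal O}'}$ there by (N4). Take its tensor product with the ULA extension of the extension by zero of $\F$, and apply (N3). This proves (\ref{eqFT}).

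Apply (\ref{eqFT}) to $\F$ and to $\widehat\F$, and use $E(\widehat\F)\subset S(\widehat\F)$. Fourier inversion gives $S(\F)\subset E(\F)$.

2. For a closed immersion $i\colon X\to P$, the set $S(i_*\F)$ is the inverse image of $S(\F)$ in $X\times_PT^*P$. So we may assume $X=\A^n$. Let $V$ be a separating space of polynomials containing the linear forms. The local ring of $V_{\cal O}$ at the generic point $\xi$ of $V_\kappa$ is the Gauss valuation ring. By Lemma \ref{lmfin}, the support $\Sigma\subset X_\xi$ of $\Psi(\F\{v\})$ is finite. By (N1) and (N2), the extension by zero of $\F\{v\}$ to $X\times V_{\cal O}$ is ULA over a neighborhood of $\xi$, outside the closure of $\Sigma$.

Pulling back by $y\mapsto v+x\cdot y$, we see that $E(\F\{v\})$ meets $y=0$ in a finite set. By the proof of 1, we have $E(\F\{v\})=S(\F)-d\bar v$. Hence $d\bar v^{-1}(S(\F))$ is finite. By Lemma \ref{lmgen}.1, the set $S(\F)$ has only finitely many points of dimension $n$, and the assertion follows.

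3. Assume $d\bar g(x)\notin SS\F$. Writing $g$ as a quotient of polynomials, we see that it is locally the pull-back of a function $g_T$ on an open subset of $X\times T$, for an affine space $T$ over $k$. Near the image of $x$, the morphism $(g_T,pr_2)$ to $\A^1\times T$ is transversal to $SS\F\times T^*_TT$. So $\F$ is ULA for it. By (N3) and (N4), the extension by zero of $\F\{g\}$ is ULA over ${\cal O}'$ near $x$, and $\Psi_x(\F\{g\})=0$.
\end{proof}

The next lemma describes how the local terms vary.

\begin{lm}\label{lmvar}
Let $B$ be a henselian local scheme, essentially smooth over $k$, with closed point $b$. Let $s_1,\ldots,s_d$ be part of a regular system of parameters and let $B^\circ\subset B$ be defined by $s_1\cdots s_d\neq0$. Let $\G\in D(X\times B)$ vanish outside $B^\circ$ and be ULA outside a closed subset $Z$ lying over $B\smallsetminus B^\circ$. Let $x$ be an isolated point of $Z_b$, purely inseparable over $b$, and let $Z_x\subset Z$ be its connected component, which is finite over $B$.

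Then there are $a_I\in M_{-|I|}(B)$, for $I\subset\{1,\ldots,d\}$, with the following property. Let $K$ be admissible with residue field $L$, and let $\beta\colon\Spec{\cal O}_K\to B$ send the generic point into $B^\circ$ and the closed point outside $B^\circ$. If $\bar\beta\in B(L)$ denotes its reduction, we have
\begin{equation}
\sum_{z\in Z_x\times_BL}{\rm Tr}_{L(z)/L}\,\ep_z(\beta^*\G)
=\sum_I\prod_{i\in I}[\lc\beta^*s_i]\cdot\bar\beta^*a_I.\label{eqvar}
\end{equation}
\end{lm}

\begin{proof}
Let $P$ be the direct image of $\G$ from the henselization of $X\times B$ at $x$ to $B$. By (N5), it is locally constant on $B^\circ$, and by base change it vanishes outside $B^\circ$. So the triangle in (N5) shows that restriction defines an isomorphism
$$\beta^*P|_{\Spec K}\to\bigoplus_z{\rm Ind}_{L(z)/L}\Psi_z(\beta^*\G).$$
Hence the left hand side of (\ref{eqvar}) is $\spe\beta^*e(P|_{B^\circ})$.

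By (\ref{eqsp}), it remains to write an arbitrary element of $M_*(B^\circ)$ in the form $\sum_I\prod_{i\in I}[s_i]\cdot a_I$ with $a_I\in M_*(B)$. We use induction on $d$. The residue along the divisor $B_1$ defined by $s_1=0$ has this form on $B_1$. Its coefficients lift to $B$: they come from a smooth affine $k$-scheme, and a morphism from $B_1$ to such a scheme extends to $B$ since $(B,B_1)$ is a henselian pair. After subtracting $[s_1]$ times the lift, the element is unramified along $B_1$, and the induction hypothesis applies.
\end{proof}

\begin{pr}\label{prA}
Let $X$ be smooth of dimension $n$ over $k$ and let $\F\in D(X_{K_k})$. There is a unique cycle $A(\F)\in H_{S(\F)}(T^*X)$ such that
\begin{equation}
(dg^*A(\F))_x=\ep_x(\F\{g\})\label{eqA}
\end{equation}
for every $L$, every function $g$ on an open subset of $X_L$ and every isolated point $x$ of $dg^{-1}(S(\F))$. It is additive in $\F$ and commutes with extension of $k$. For a closed immersion $i$, we have $A(i_*\F)=i_!A(\F)$.
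\end{pr}

\begin{proof}
Put $S=S(\F)$. Uniqueness and the compatibilities follow from (\ref{eqA}), Lemma \ref{lmgen}.2 and (M2). We first construct the cycle with coefficients in $M[1/p]$.

Assume that $X$ is affine. Let $v$ be a generic function, $V$ its space, $N=\dim V$ and $Z=\delta^{-1}(S)\subset X\times V$. The $0$-cycle $\ep(\F\{v\})$ descends to $k(V)$. By Lemma \ref{lmgen}.1, this gives a coefficient at each point of $Z$ of dimension $N$. Let $\alpha$ be this family of coefficients.

The complex $\F$ is defined over the fraction field of the henselization $R$ of $k[s]_{(s)}$, for some root $s$ of $\pi$. By (N2) and the definition of $S$, the extension by zero of $\F\{v\}$ to $X\times V\times\Spec R$ is ULA over $V\times\Spec R$ outside $Z\times\{s=0\}$.

Let $z\in Z$ be isolated in its fiber over $b\in V$. Let $T$ be the finite \'etale local cover of the henselization of $V$ at $b$ whose residue field is the separable closure of $k(b)$ in $k(z)$. Apply Lemma \ref{lmvar} to the henselization of $T\times\Spec R$ at its closed point on $s=0$, with $d=1$ and $s_1=s$. We obtain a component $Z_z\subset Z\times_VT$ finite over $T$ and an element $a=a_\emptyset|_T\in M_0(T)$ such that, for every $g\in T(L)$,
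\begin{equation}
\sum_{x\in Z_z\times_TL}{\rm Tr}_{L(x)/L}\,\ep_x(\F\{g\})=g^*a.\label{eqga}
\end{equation}
Taking for $g$ the generic point, we see that the push-forward of $\alpha|_{Z_z}$ to $T$ is $a$.

If $\dim z=N-1$, then $z$ is isolated in its fiber by Lemma \ref{lmgen}.1, and $T$ is a trait. The push-forward of the residue of $\alpha$ at $z$ is the residue of $a$, which is $0$. This push-forward is along a purely inseparable extension, so the residue of $\alpha$ at $z$ is $0$. Thus $\alpha$ is a cycle by (M3). By (M1), we have $\alpha=\delta^*A(\F)$ for a unique cycle $A(\F)$ on $S$.

For $g\in V(L)$ and an isolated $x\in X(L)$, let $z$ be the image of $(x,g)$. Then (\ref{eqga}) and (M2) give (\ref{eqA}). The case of a closed point $x$ follows by extending $L$. By Lemma \ref{lmgen}.2, the cycle does not change if we enlarge $V$, and it commutes with restriction to affine open subsets and with extension of $k$. Hence it glues for general $X$ and satisfies (\ref{eqA}) for all $g$.

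It remains to show that the rank $m_a\in\Z[1/p]$ of the coefficient of an $n$-dimensional component $S_a$ is an integer. We follow the argument of Beilinson and Deligne for $CC\F$ in \cite{CC}. We may assume that $k$ is algebraically closed and $X=\A^n$. Let $(x,\xi)\in S_a$ be a closed point where $S$ is smooth, and let $\Theta\subset W\oplus W^\vee$ be the tangent space, with $W=k^n$. The Hessians of quadratic polynomials are the symmetric forms if $p\neq2$ and the alternating forms if $p=2$.

Choose $g$ with $dg(x)=\xi$ whose Hessian $H$ minimizes the dimension of the kernel of $\Theta\to W^\vee$, $(w,\lambda)\mapsto\lambda-Hw$. The kernel is a subspace $W_1\subset W$, and the cokernel is dual to a subspace $W_2\subset W$ of the same dimension. Adding to $H$ a general multiple of a Hessian $H'$ lowers this dimension by at least the rank of $H'$ on $W_1\times W_2$. So either $W_1=0$, or $p=2$ and $W_1=W_2$ is a line. In the first case, $dg$ meets $S$ transversely and $m_a=\rank\Psi_x(\F\{g\})$ is an integer.

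In the second case, consider $\F\boxtimes\Lambda$ on $X\times\A^1_t$. By Proposition \ref{prS}.1 and the K\"unneth formula, we have $S(\F\boxtimes\Lambda)\subset S\times T^*_{\A^1}\A^1$. By (\ref{eqA}) for $v+t^3$ and (\ref{eqLa}) for $t^3$, the multiplicity of $S_a\times T^*_{\A^1}\A^1$ is $-m_a$. For this component and the function $g$, the space $W_1=W_2$ is a plane. It carries a non-degenerate alternating form, so we are reduced to the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $CC^e\F=A(\F_{K_k})$. It is supported on $SS\F$ by Proposition \ref{prS}.3 and is unique by Lemma \ref{lmgen}.2. Let $e$ be the rank. By (\ref{eqLa}), the equality (\ref{eqMil}) is the Milnor formula satisfied by $CC\F$. By Lemma \ref{lmgen}.1, for general $g\in V(\bar k)$, the section $dg$ meets each component of $SS\F$ at an isolated point lying on no other component. Hence $CC^e\F=CC\F$.
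\end{proof}

\medskip

We now vary the dependence on $\pi$. The absolute Galois group of $k$ has $p$-cohomological dimension $\leqq1$. So the surjection onto it from that of $K_k$ has a section. Fix one and let $K^\flat$ be its fixed field. It is admissible, and the strict henselization of its valuation ring ${\cal O}^\flat$ has algebraically closed fraction field. By (N1), every $\F\in D(X_{K_k})$ has a ULA extension over ${\cal O}^\flat$. Let $\F_0\in D(X)$ be its closed fiber, which is a descent of $\Psi\F$ to $k$. Let $\F^{(r)}$ be the base change of $\F$ by $\theta_r$.

\begin{lm}\label{lmr}
Let $g$ be a function on an open subset $U\subset X_L$ such that the support $\Sigma$ of $\Psi(\F_0\{g\})$ is finite. For every sufficiently large $r$, the complex $\Psi(\F^{(r)}\{g\})$ is supported on $\Sigma$, and $\ep(\F^{(r)}\{g\})=\ep(\F_0\{g\})$.
\end{lm}

\begin{proof}
By (N2), the ULA extension descends to a ULA complex $\widetilde\F$ over a subring $R\subset{\cal O}^\flat$ which is a henselization of $k[s]_{(s)}$. Let $B_c$ be the henselization of $\Spec L[s/\tau^c,\tau]$ at the origin, and put $\G=\widetilde\F\otimes\bar\LL(g/\tau)$ on $U\times_LB_c$.

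The limit of the $B_c$ is the spectrum of a valuation ring of rank two. The complex $\G$ is ULA over its open subset $\tau\neq0$, and its fiber at the prime of height one is $\F_0\otimes\LL(g/\tau)$. So by (N1), it agrees with the ULA extension of its generic fiber outside $Z=\Sigma\times\{\tau=0\}$. By (N2), it is ULA outside $Z$ over some $B=B_c$.

Let $x\in\Sigma$. We may assume that $x$ is rational over $L$. Apply Lemma \ref{lmvar} with $d=1$ and $s_1=\tau$ to two morphisms $\beta$. The first is given by $s=0$ and $\tau=\pi$, and $\beta^*\G=\F_0\{g\}$. The second takes values in the admissible field $K^\flat\otimes_{K_k,\theta_r}K_L$ and is given by $R\subset K^\flat$ and $\tau=\pi$. For large $r$, it sends $s/\tau^c$ to the maximal ideal, and $\beta^*\G=\F^{(r)}\{g\}$. This proves the assertion on the support. In both cases, the right hand side of (\ref{eqvar}) is $a_\emptyset(b)$.
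\end{proof}

\begin{pr}\label{prdeg}
Let $\Gm$ act on $X$ and let ${\cal H}\in D(X)$. Let $\F=\pi_*{\cal H}\in D(X_{K_k})$ be its translate by $\pi\in\Gm(K_k)$, and let ${\cal A}$ be the cycle on $T^*X\times\Gm$ formed by the translates $\mu_*CC^e{\cal H}$. Let $C\subset T^*X$ be a closed conical subset containing $SS\F_0$, all the $S(\F^{(r)})$ and the support of $\spe{\cal A}$. Then
$$\spe{\cal A}=CC^e\F_0\quad\text{in }H_C(T^*X).$$
\end{pr}

\begin{proof}
For rational $r>0$, put $A_r=A(\F^{(r)})$ and let ${\cal A}_r^\pm$ be its pull-back to $T^*X\times\Gm$ by $(\xi,\mu)\mapsto\mu^{\pm1}\xi$. Put ${\cal A}_0^+={\cal A}$. The closure of the support of ${\cal A}_r^\pm$ has a fiber of dimension $\leqq\dim X$ at $\mu=0$, so $\spe{\cal A}_r^\pm$ is a cycle. We prove the following equalities of cycles.

(1) If $r>0$ is irrational, $A_{r'}$ is independent of the rational number $r'$ close to $r$.

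(2) If $r\geqq0$ is rational, $A_{r'}=\spe{\cal A}_r^\pm$ for $r'>0$ such that $\pm(r'-r)>0$ is small.

(3) If $r$ is large, $A_r=CC^e\F_0$.

\noindent
These imply the assertion. Indeed, since $C$ is conical, (M5) gives $\spe{\cal A}_r^\pm=A_r$ in $H_C(T^*X)$ for $r>0$. So the class of $A_r$ extends to a locally constant function on the real interval $(0,\infty)$. It equals $\spe{\cal A}$ near $0$ and $CC^e\F_0$ near $\infty$.

By Lemma \ref{lmgen}.2, it suffices to prove (1)--(3) after pull-back by $dv$, where $v$ is a generic function on a member $U$ of a finite affine open covering. Let $L$ be its field of definition. Then (3) follows from Lemma \ref{lmr}.

For (1) and (2), let $\G$ be the complex on $U_L\times\Gm^2$ with fiber $s_*{\cal H}\otimes\LL(v/\tau)$ at $(s,\tau)$. Call a monomial $s^i\tau^j$ positive if $ir'+j>0$ for all $r'$ sufficiently close to $r$, on the given side in case (2). This total order defines a valuation ring ${\cal O}$ of $L(s,\tau)$ with residue field $L$. It is the filtered union of the local rings at the origin of $\Spec L[s_1,s_2]$, for the bases $s_1,s_2$ of the group of monomials consisting of positive elements. In case (1), it has rank one. In case (2), it has rank two, and we take for $s_1$ the positive generator of the monomials with $ir+j=0$. Then its prime of height one lies over the generic point of $s_2=0$ and has residue field $L(s_1)$.

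Every non-zero prime of ${\cal O}$ contains $\tau$. By Lemma \ref{lmfin}, the nearby cycles of $\G$ at these primes have finite supports $\Sigma\subset U_L$ and, in case (2), $\Sigma'\subset U_{L(s_1)}$. So the extension by zero of $\G$ is ULA over ${\cal O}$ outside the union of $\Sigma\times\{s_1s_2=0\}$ and the closure of $\Sigma'$. By (N2), for a suitable basis, it satisfies the assumption of Lemma \ref{lmvar} over the henselization $B$ of $\Spec L[s_1,s_2]$ at the origin $b$, with $Z$ quasi-finite over $B$.

Let $x$ be a closed point of $U_L$. Extending $L$ and enlarging $Z$, we may assume that $x$ is a rational point of $Z_b$. Let $a_I$ be as in Lemma \ref{lmvar}. For $r'$ as in (1) or (2), in a range independent of $x$, the substitution $(s,\tau)=(\pi^{r'},\pi)$ sends $s_1$ and $s_2$ to positive powers of $\pi$. So (\ref{eqvar}) gives
$$(dv^*A_{r'})_x=a_\emptyset(b).$$
This proves (1).

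For (2), let $L'$ be the perfect closure of the henselization of $L(\mu)$ at $\mu=0$. Substitute $(s,\tau)=(\pi^r,\mu^{\mp1}\pi)$ if $r>0$ and $(s,\tau)=(\mu,\pi)$ if $r=0$. Then $s_1$ becomes a positive power of $\mu$, and $s_2$ becomes a power of $\mu$ times a positive power of $\pi$. This defines $\beta\colon\Spec{\cal O}_{K_{L'}}\to B$. By (\ref{eqA}), the fiber of $dv^*{\cal A}_r^\pm$ over $L'$ is $\ep(\beta^*\G)$. Since $\spe$ commutes with pull-back and push-forward, $(dv^*\spe{\cal A}_r^\pm)_x$ is the specialization at $\mu=0$ of (\ref{eqvar}). Each $\lc\beta^*s_i$ is a power of $\mu$, so this is again $a_\emptyset(b)$.
\end{proof}

If $\F\in D(X)$ has proper support, we put
$$\partial(\F)=\deg0^*CC^e\F-e(R\Gamma(X_{\bar k},\F))\in M_0(k),$$
where $0$ is the zero section. It is additive in $\F$, and its vanishing is Theorem \ref{thmB} for $Y=\Spec k$. If (\ref{eqmain}) holds for $f$ and $\F$, then $\partial(Rf_*\F)=\partial(\F)$. If the support is finite, then $\partial(\F)=0$, by (\ref{eqMil}) for $g=0$ and since $e$ commutes with transfers.

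\begin{lm}\label{lmff}
{\rm 1.} Theorem {\rm \ref{thmB}} holds if $f$ is a closed immersion or is finite and flat.

{\rm 2.} We have $\partial({\cal H})=0$ for every ${\cal H}\in D(\PP^1)$.
\end{lm}

\begin{proof}
1. Closed immersions are treated in Proposition \ref{prA}. Let $f$ be finite and flat, and put $C=SS\F$. Let $\rho\colon E\to Y$ be the vector bundle $\Spec{\rm Sym}(f_*{\cal O}_X)$ and let $i\colon X\to E$ be the canonical closed immersion. The multiples $i_\mu=\mu\cdot i$ form a finite morphism $X\times\A^1\to E\times\A^1$. We have $\rho i_\mu=f$, and $i_0$ is the composition of $f$ with the zero section.

Apply Proposition \ref{prdeg} to ${\cal H}=i_*\F$. The translate is $i_{\pi*}\F$, and the closed fiber of its ULA extension is $i_{0*}\F$. For a function $g$ on an open subset of $E_{{\cal O}'}$, we have
$$\Psi\bigl((i_{\pi^r*}\F)\{g\}\bigr)=i_{0*}\Psi\bigl(\F\{g\circ i_{\pi^r}\}\bigr),$$
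and $g\circ i_{\pi^r}$ reduces to $\bar g\circ i_0$. So $S(i_{\pi^r*}\F)\subset i_{0\circ}C$ by Proposition \ref{prS}.3. The cycle ${\cal A}$ is supported on the closed subset of $T^*E\times\A^1$ with fibers $i_{\mu\circ}C$. Hence $\spe{\cal A}=CC^ei_{0*}\F$ with support in $i_{0\circ}C$.

Now apply $\rho_!$. By the case of closed immersions, the right hand side becomes $CC^ef_*\F$. The class $\rho_!{\cal A}$ is supported on $f_\circ C\times\Gm$. So by (M5), the left hand side becomes its value $\rho_!i_!CC^e\F=f_!CC^e\F$ at $\mu=1$.

2. The group $M_0(k)$ injects into $M_0$ of the perfect closure of $k(t)$. So we may assume that $k$ is infinite, and then that ${\cal H}$ is locally constant near $\infty$. Let $P\in D(\Spec k)$ be its fiber there. Apply Proposition \ref{prdeg} to the standard action and to $C=T^*\PP^1$. We get $CC^e{\cal H}=CC^e\F_0$ in $H_C(T^*\PP^1)$. The complexes ${\cal H}$ and $\F_0$ have the same cohomology by proper base change. Outside $0$, the complex $\F_0$ is the pull-back $P_{\PP^1}$ of $P$. Hence
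$$\partial({\cal H})=\partial(\F_0)=\partial(P_{\PP^1}).$$
The double covering $h(x)=x+1/x$ is split at $\infty$. By 1 and by this equality for $h_*P_{\PP^1}$, we have $\partial(P_{\PP^1})=\partial(h_*P_{\PP^1})=2\,\partial(P_{\PP^1})$. Thus $\partial(P_{\PP^1})=0$.
\end{proof}

\begin{pr}\label{prFr}
Let $d\geqq0$. Assume that, over every $L$, we have $\partial=0$ for all complexes with proper support of dimension $\leqq d$. Then Theorem {\rm \ref{thmB}} holds whenever the fibers of the support of $\F$ over $Y$ have dimension $\leqq d$.
\end{pr}

\begin{proof}
Put $n=\dim X$ and $m=\dim Y$. For a power $q>1$ of $p$, let $\varphi\colon X\to X'$ be the relative $q$-th Frobenius over $k$. We also write $\varphi$ for $\varphi\times1_Y$. Let $\F_1\in D(X\times Y)$ be the direct image of $\F$ by the graph of $f$, put $\F'=\varphi_*\F_1$, and let $\rho\colon X'\times Y\to Y$ be the projection. By Lemma \ref{lmff}.1, we have
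$$f_!CC^e\F=\rho_!CC^e\F'\quad\text{in }H_{f_\circ SS\F}(T^*Y).$$
Let $C'$ be the closure of the set of points with non-zero coefficient in $CC^e\F'$. It suffices to prove the following for all large $q$.

(1) The image of $C'$ in $T^*Y$ has dimension $\leqq m$. Hence $\rho_!CC^e\F'$ is defined as a cycle on $\rho_\circ C'\subset f_\circ SS\F$.

(2) This cycle equals $CC^eRf_*\F$.

Both assertions are local on $Y$, so we assume that $Y$ is affine. Let $u$ be a generic function on $Y$, with space $V_Y$ and field of definition $L$. Put $\G=(\F_1\{u\})_0\in D((X\times Y)_L)$. It does not depend on $q$. By Lemma \ref{lmfin}, it is supported over a finite set $\Sigma\subset Y_L$. So it is the direct sum of its fibers $\G_y$, which have proper supports of dimension $\leqq d$. Let $A'$ be the pull-back of $CC^e\F'$ by $1\times du$ to the vector bundle $E=(T^*X'\times Y)_L$. Since $u$ is generic, $A'$ is a cycle with support of dimension $\leqq n$.

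Let $U$ be a member of a finite affine open covering of $X_L$. Let $v$ be a generic function either on $U\times Y$ or on $U$. In both cases, $\Psi(\G\{v\})$ has finite support by Lemma \ref{lmfin}. Write $v^q=\varphi^*w$. The differential of $w$ along $Y$ is $0$, and its partial derivatives along $X'$ are the $q$-th powers of those of $v$ along $X$. So $dw$ is a section of $E$. It is the generic member of a separating space for $E$ in the first case, and for $T^*X'$ in the second. In both cases, the inverse image of $SS\F'$ by $d(u+w)$ is finite, by counting dimensions. For large $q$, we have
\begin{equation}
dw^*A'=\ep(\F'\{u+w\})=\varphi_*\ep\bigl((\F_1\{u\})^{(q)}\{v\}\bigr)=\varphi_*\ep(\G\{v\}).\label{eqFr}
\end{equation}
The first equality is (\ref{eqMil}). The second follows from the invariance under $\theta_q$ and from $\LL(v^q/\pi^q)\simeq\LL(v/\pi)$. The third is Lemma \ref{lmr}.

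By the first case of (\ref{eqFr}) and Lemma \ref{lmgen}.2, the cycle $A'$ is supported over $\Sigma$. Suppose that a generic point $s$ of $C'$ has an image $s_Y\in T^*Y$ of dimension $>m$. The generic point of the inverse image of $s_Y$ in $Y\times V_Y$ has dimension $>\dim V_Y$. It dominates $V_Y$, by Lemma \ref{lmgen}.1 applied to an $m$-dimensional subvariety of the closure of $s_Y$. So $s$ gives a point with non-zero coefficient in $A'$ lying over a non-closed point of $Y_L$. This contradiction proves (1).

For (2), we compare the pull-backs by $du$ at a closed point $y\in Y_L$. Extending $L$, we may assume that $y$ is rational. Let $A'_y$ be the cycle on $T^*X'_L$ obtained by pushing forward the part of $A'$ over $y$. By the second case of (\ref{eqFr}), we have
$$dw^*A'_y=\varphi_*\ep(\G_y\{v\})=\ep((\varphi_*\G_y)\{w\})=dw^*CC^e\varphi_*\G_y,$$
where we used $\theta_q$ again. Hence $A'_y=CC^e\varphi_*\G_y$ by Lemma \ref{lmgen}.2. By (M2) and the assumption $\partial(\varphi_*\G_y)=0$, we obtain
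$$(du^*\rho_!CC^e\F')_y=\deg0^*A'_y=e(R\Gamma(X_{\bar L},\G_y)).$$
By proper base change, the restriction of $\Psi_y((Rf_*\F)\{u\})$ to the field $K^\flat$ over $L$ is the pull-back of $R\Gamma(X_{\bar L},\G_y)$. So the last term is $\ep_y((Rf_*\F)\{u\})=(du^*CC^eRf_*\F)_y$. Lemma \ref{lmgen}.2 gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{prFr}, it suffices to show that $\partial(\F)=0$ for every $\F$ with proper support. We use induction on the dimension $d$ of the support, over all $L$ at once. The case $d=0$ was noted above.

Let $d\geqq1$. By additivity, we may assume that $\F$ is the extension by zero of a complex on an irreducible affine locally closed subset $U\subset X$ of dimension $d$, with proper closure. Let $W\subset X\times\PP^1$ be the closure of the graph of a non-constant function on $U$, and let $\widetilde\F$ be the extension by zero from the graph. Both projections are non-constant on the irreducible proper variety $W$. So their fibers have dimension $\leqq d-1$. By the induction hypothesis and Proposition \ref{prFr}, the equality (\ref{eqmain}) holds for $\widetilde\F$ and both projections. Hence
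$$\partial(\F)=\partial(Rpr_{1*}\widetilde\F)=\partial(\widetilde\F)=\partial(Rpr_{2*}\widetilde\F)=0$$
by Lemma \ref{lmff}.2.
\end{proof}

For a morphism to a curve, we obtain a conductor formula for every additive invariant.

\begin{cor}
In Theorem {\rm \ref{thmB}}, assume that $Y$ is a curve. Let $t$ be a local coordinate at a rational point $y$, and assume that $f$ is $SS\F$-transversal over a punctured neighborhood of $y$. Then
$$\ep_y((Rf_*\F)\{t\})=\deg\bigl(d(t\circ f)^*CC^e\F\bigr)$$
in $M_0(k)$, where the class on the right is supported on the fiber of $y$.
\end{cor}

\begin{proof}
Near $y$, the section $dt$ meets $f_\circ SS\F$ at most over $y$. Pull back (\ref{eqmain}) by $dt$ and apply (\ref{eqMil}) and (M2).
\end{proof}

For the rank, the left hand side is minus the Artin conductor by (\ref{eqLa}), and the case of a surface $X$ gives the conductor formula of \cite{prop}. For the determinant, the corollary computes the local $\ep$-factor of $Rf_*\F$ at $y$, modulo roots of unity of $p$-power order.

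We close with the limits of the result. We do not treat modules with $\eta\neq0$ when $p=2$, nor motivic spectra outside the heart. For $p\neq2$, the group $\Delta$ in example (b) cannot be replaced by a larger quotient of $\Lambda^\times$. Indeed, let $k$ be finite and let $\chi$ be a character of $k((t))^\times$. The functions $t$ and $t+t^2/2$ have the same differential at $0$. So a cycle whose coefficients are characters assigns them the same local term. But $\ep_0(\chi,(1+t)dt)=\chi(1+t)\,\ep_0(\chi,dt)$ \cite[3.1.5]{La}, and $\chi(1+t)$ can be any element of $p$-power order in $\Lambda^\times$.

\end{document}
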